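\documentclass[a4paper,11pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\JJJ}{\mathcal{J}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\syn}{\mathrm{Syn}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ul}{\underline}
\newcommand{\hatotimes}{\mathbin{\hat\otimes}}
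\DeclareMathOperator{\FG}{FG}
\DeclareMathOperator{\DC}{DC}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Win}{Win}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}

\begin{document}

\title{Divided crystals and Grothendieck--Messing theory\\ in higher weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begingroup
\renewcommand{\thefootnote}{}
\footnotetext{2020 Mathematics Subject Classification. 14F30, 14L05}
\footnotetext{Key words. $F$-gauges, windows, Fontaine--Laffaille modules, deformations}
\endgroup

\maketitle

\begin{abstract}
We extend divided Dieudonn\'e crystals to Hodge--Tate weights in $[0,p-2]$ and prove that they classify perfect prismatic $F$-gauges of these weights over every $p$-adic formal scheme. This is one case of a Grothendieck--Messing theorem for thickenings with divided powers of higher order, which also applies in characteristic $p$. For arbitrary weights we prove a lifting theorem with an explicit loss of $p$-adic precision.
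\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a $p$-adic formal scheme $X$. Crystalline methods give two basic results on $p$-divisible groups over $X$. The theorem of Grothendieck and Messing \cite{Messing} identifies their deformations along a nilpotent PD thickening with deformations of the Hodge filtration. A theorem of Lau \cite{Lau:Divided} identifies the groups themselves with divided Dieudonn\'e crystals, provided that $p\ge 3$ and that the reduction of $X$ modulo $p$ is $F$-finite and $F$-nilpotent.

By \cite{ALB, GM}, $p$-divisible groups are the prismatic $F$-gauges in vector bundles with Hodge--Tate weights $0$ and $1$. The cohomology of a smooth proper family of relative dimension $w$ lies in the larger category
\[
\FG_w(X)\subseteq\Perf(X^{\syn})
\]
of perfect $F$-gauges with weights in $[0,w]$. We show that both crystalline theorems extend to this category when $w\le p-2$. The base may be ramified, singular, or non-flat, and the coefficients may have torsion. The deformation theorem survives for every $w$ at the cost of a bounded loss of precision.

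The objects are easiest to describe when $X$ is quasi-syntomic and flat over $\ZZ_p$. In this case the quasi-syntomic site of $X$ carries the torsion free sheaf of rings $\OOO^{\cris}$ of Fontaine and Messing \cite{FM}, with its Frobenius $\varphi$ and the divided powers $\III^{[i]}$ of the kernel of $\OOO^{\cris}\to\OOO$. We put $\III^{[i]}=\OOO^{\cris}$ for $i\le 0$.

\begin{Defn}
\label{De:Int-DC}
Let $X$ be quasi-syntomic and flat over $\ZZ_p$, and let $w\le p-1$. A locally free divided crystal with weights in $[0,w]$ consists of a finite locally free $\OOO^{\cris}$-module $\MMM$, submodules $\MMM_i\subseteq\MMM$, and $\varphi$-linear maps $\Phi_i:\MMM_i\to\MMM$ for $0\le i\le w$, subject to two conditions.
\begin{enumerate}
\item Locally $\MMM=\LLL_0\oplus\ldots\oplus\LLL_w$ with $\MMM_i=\bigoplus_k\III^{[i-k]}\LLL_k$.
\item We have $p^i\Phi_i=\Phi_0$ on $\MMM_i$, and the images of the $\Phi_i$ generate $\MMM$.
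\end{enumerate}
\end{Defn}

For $w=1$ this is Lau's definition, read in the quasi-syntomic topology. For general $X$ we use derived de Rham cohomology in place of $\OOO^{\cris}$, and we allow perfect complexes. The resulting category of divided crystals is denoted by $\DC_w(X)$; see Definition \ref{De:DC}.

\begin{Thm}
\label{Th:Int-DC}
(Theorem \ref{Th:DC})
For every $p$-adic formal scheme $X$ and $0\le w\le p-2$ there is a natural equivalence
\[
\FG_w(X)\xrightarrow{\ \sim\ }\DC_w(X),
\]
under which vector bundles correspond to locally free divided crystals.
\end{Thm}

The bound on $w$ cannot be improved (Remark \ref{Rk:sharp}).

To state the deformation theorem we need a stronger form of divided powers. Let $\dR_P$ denote the $p$-complete derived de Rham cohomology of a ring $P$ over $\ZZ_p$, with its Hodge filtration. \emph{Divided powers of order $j$} on a surjection $P'\to P$ are a diagonal arrow in the square
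\begin{equation}
\label{Eq:square}
\vcenter{\xymatrix@M+0.2em{
\dR_{P'} \ar[r] \ar[d] & \dR_P \ar[d] \ar@{-->}[dl]_\rho \\
\dR_{P'}/\Fil^j \ar[r] & \dR_P/\Fil^j .
}}
\end{equation}
They exist for $\ZZ_p\to\ZZ/p^m$ when $j\le p-1$, and for $\ZZ_p[x]/x^a\to\ZZ_p[x]/x^b$ when $ja\le pb$ (Lemma \ref{Le:examples}). The arrow $\rho$ allows us to evaluate a crystal on the thickening together with its connection, as is needed to speak of Griffiths transversality.

\begin{Thm}
\label{Th:Int-GM}
(Theorem \ref{Th:GM})
Let $P'\to P$ carry divided powers of order $j$, where $w<j\le p$. Let $X'$ be any $p$-adic formal scheme over $P'$, and let $X=X'\otimes^L_{P'}P$. Then $\FG_w(X')$ is equivalent to the category of objects of $\FG_w(X)$ equipped with a lift of the Hodge filtration to $X'$.
\end{Thm}

Here lifts are taken in the category of filtered crystals, so transversality is part of the datum; see Definition \ref{De:lift}.

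In large weights the Hodge filtration has to be replaced by its integral refinement, the Nygaard filtration. Let $X_m=X\otimes^L\ZZ/p^m$.

\begin{Thm}
\label{Th:Int-all}
(Theorem \ref{Th:all})
Let $w\ge 0$ be arbitrary, let $c=\lceil (w+1)/(p-1)\rceil$, and let $m\ge 1$. Suppose we are given $E\in\FG_w(X_{m+2c})$ and a lift to $X$ of the Nygaard filtration of $E|_{X_{m+c}}$. Then $E|_{X_m}$ has a canonical lift to $\FG_w(X)$ with the given filtration. Every object of $\FG_w(X)$ is recovered in this way from its reduction and its own filtration.
\end{Thm}

\subsection*{Outline of the proof}

By descent we may work over a semiperfectoid ring $S$. There, $F$-gauges are windows over a frame given by the prismatic cohomology of $S$ with its Nygaard filtration. The three theorems all come from one statement, which has no restriction on $w$.

\begin{Thm}
\label{Th:Int-inv}
(Theorem \ref{Th:invariance})
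A homomorphism of complete frames which is an isomorphism on the graded pieces of degree at most $w$ induces an equivalence on windows with weights in $[0,w]$.
\end{Thm}

The homomorphism need not be surjective, and there is no nilpotence hypothesis to check. The proof writes it as the limit of a tower in which the Frobenius of each stage factors through the preceding stage. For Theorems \ref{Th:Int-DC} and \ref{Th:Int-GM} we apply this to a frame which combines the ring of the closed subscheme with the graded pieces of the thickening. For Theorem \ref{Th:Int-all} we apply it to a quotient of the prismatic frame in which the distinguished element divides $p^c$.

\subsection*{Implications for Fontaine--Laffaille theory}

Since Theorem \ref{Th:Int-DC} is an equivalence of stable $\infty$-categories, it identifies prismatic syntomic cohomology with the syntomic cohomology of Fontaine and Messing, integrally and with coefficients.

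\begin{Cor}
(Corollary \ref{Co:cohomology})
Let $E\in\FG_{p-2}(X)$ have the divided crystal $\MMM$. For $0\le i\le p-2$ we have
\[
R\Gamma(X^{\syn},E\{i\})\cong
\fib\big(1-\Phi_i:R\Gamma(X,\MMM_i)\to R\Gamma(X,\MMM)\big).
\]
\end{Cor}

The next result was predicted by Terentiuk, Vologodsky, and Xu in the introduction of \cite{TVX}.

\begin{Cor}
(Theorem \ref{Th:Faltings})
Let $p\ge 3$ and let $X$ be smooth over the Witt ring of a perfect field. There is an exact fully faithful functor from Faltings' category of torsion Fontaine--Laffaille modules over $X$ with weights in $[0,p-2]$ to coherent sheaves on $X^{\syn}$.
\end{Cor}

\begin{Remark}
Three limits should be noted. We treat perfect complexes only, while \cite{TVX} also predicts an equivalence for all quasi-coherent complexes when $X$ is smooth. Over bases which are not quasi-syntomic our crystals are derived, so we do not decide whether the finiteness conditions of \cite{Lau:Divided} can be dropped. Finally, we do not know the optimal loss in Theorem \ref{Th:Int-all}.
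\end{Remark}

\subsection*{Previously known cases}

\begin{enumerate}
\item
For weights $0$ and $1$, Gardner and Madapusi \cite{GM} prove a Grothendieck--Messing theorem for $F$-gauges along all nilpotent PD thickenings. Classifications by windows in these weights are given in \cite{Lau:Divided, MM, HL}.
\item
For $X=\Spf W(k)$, Terentiuk, Vologodsky, and Xu \cite{TVX} identify $F$-gauges with weights in $[0,p-2]$ with a derived category of the modules of Fontaine and Laffaille \cite{FL}.
\item
For vector bundles over a smooth formal $W(k)$-scheme, the corresponding equivalence is due to Imai, Kato, and Youcis \cite{IKY}, who also discuss related results of Hokaj and W\"urthen. Work in progress on the torsion case is announced in \cite[Remark 1.11]{GL}.
\item
For Tate twists over quasi-syntomic rings, the comparison of the two syntomic cohomologies is \cite[Theorem F]{AMMN}. Hauck \cite{Hauck} has versions with coefficients for smooth proper $X$. Brun's comparison of relative $K$-theory and cyclic homology \cite{Brun} is a $K$-theoretic forerunner of Theorem \ref{Th:Int-GM} for nilpotent ideals.
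\end{enumerate}

\subsection*{Relation with other methods}

Graded frames were introduced in \cite{Lau:Higher}, and animated ones in \cite{GM}. Theorem \ref{Th:Int-inv} belongs to the tradition of Zink's unique lifting lemma \cite{Zink}, and our relative frame imitates his frame for a PD thickening. The tower in its proof is a categorical form of the successive approximations that compare crystalline and Breuil--Kisin type modules in \cite{Faltings:Ramified, Caruso-Liu, Cais-Lau}. The ideal used in large weights is modelled on Fontaine's ideals $I^{[j]}$ \cite{Fontaine} and on their use by Tsuji \cite{Tsuji}. That torsion $F$-gauges of bounded weight over $\ZZ_p$ are insensitive to killing a high power of $v_1$ was observed in \cite{TVX, HLS}.

\bigskip
\noindent
Sections \ref{Se:filtered} and \ref{Se:frames} are formal and lead to Theorem \ref{Th:Int-inv}. Section \ref{Se:gauges} lists the facts we take from prismatic cohomology. Theorem \ref{Th:Int-GM} is proved in section \ref{Se:GM}, and Theorem \ref{Th:Int-DC} in section \ref{Se:divided}. Section \ref{Se:explicit} translates divided crystals into classical terms, and section \ref{Se:all} treats arbitrary weights.

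\section{Filtered rings}
\label{Se:filtered}

Unless they are said to be discrete, rings are $E_\infty$-algebras over $\ZZ$ and modules are objects of derived $\infty$-categories. Tensor products, quotients by elements, limits, and completions are derived, and formal schemes may be derived. A thick subcategory is a stable subcategory which is closed under retracts.

Give $t$ the degree $-1$. For a graded $\ZZ[t]$-module $M$ we put
\[
\gr^iM=\cofib(t:M_{i+1}\to M_i).
\]

\begin{Defn}
A filtered ring is a graded $\ZZ[t]$-algebra $R$ with $\gr^iR=0$ for $i<0$. Let $R(-i)$ be the free graded $R$-module with a generator of degree $i$. For $w\ge 0$ let $\PPP_w(R)$ be the thick subcategory of graded $R$-modules generated by $R(-i)$ for $0\le i\le w$. An object of $\PPP_w(R)$ is projective if it is a retract of a finite direct sum of these generators.
\end{Defn}

One should think of $R_i$ as the $i$-th step of a filtration of the ring $R_0$. For $M\in\PPP_w(R)$ we have $M_0=M[1/t]_0$. Hence $M\mapsto M_0$ is a functor $\PPP_w(R)\to\Perf(R_0)$ which commutes with base change.

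For $j\ge 1$ there is a filtered ring $R/\Fil^j$ whose component of degree $i$ is $\cofib(R_j\to R_i)$ for $i\le j$ and zero for $i\ge j$. It inherits its ring structure because, among graded $\ZZ[t]$-modules with $\gr^i=0$ for $i<0$, those with $\gr^i=0$ for $i<j$ form a tensor ideal. The projection $R\to R/\Fil^j$ is an isomorphism on $\gr^i$ for $i<j$.

\begin{Lemma}
\label{Le:glue}
Let $R\to R'$ be a homomorphism of filtered rings which is an isomorphism on $\gr^i$ for $i<w$. Then the functor
\[
\PPP_w(R)\to\PPP_w(R')\times_{\Perf(R'_0)}\Perf(R_0)
\]
is an equivalence.
\end{Lemma}

\begin{proof}
The complex of maps $R(-a)\to R(-b)$ is $R_{a-b}$. So full faithfulness means that $R_i\to R'_i\times_{R'_0}R_0$ is an isomorphism for $i\le w$. This is clear for $i\le 0$. For $i>0$ it holds because the cofibre of $R_i\to R_0$ is a successive extension of the $\gr^kR$ with $0\le k<i$.

The essential image is therefore thick. Let $(M',N)$ be an object of the target. The image of $R\otimes_{R_0}N$ maps to it with cofibre $(T(M'),0)$, where
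\[
T(M')=\cofib(R'\otimes_{R'_0}M'_0\to M').
\]
The functor $T$ is exact. Hence $T(M')$ lies in the thick subcategory generated by the modules $T(R'(-i))=\cofib(t^i:R'\to R'(-i))$ for $0\le i\le w$. The pair $(T(R'(-i)),0)$ is the image of $\cofib(t^i:R\to R(-i))$. Thus $(T(M'),0)$ lies in the essential image, and so does $(M',N)$.
\end{proof}

For a graded $R$-module $M$ let $\bar M=M\otimes_R\gr^0R$, a graded $\gr^0R$-module.

\begin{Lemma}
\label{Le:Nakayama}
Let $R$ be a filtered ring such that the kernel of $\pi_0R_0\to\pi_0\gr^0R$ lies in the Jacobson radical.
\begin{enumerate}
\item
If all $R_i$ are connective, a perfect graded $R$-module $M$ lies in $\PPP_w(R)$ iff $\bar M$ is concentrated in the degrees $[0,w]$.
\item
If $R_i$ is connective for $i\le\max(w,1)$, then $M\in\PPP_w(R)$ is projective iff $\bar M$ is finite projective over $\gr^0R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
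Both conditions are clearly necessary. Choose an interval $[a,b]\supseteq[0,w]$ such that $M$ lies in the thick subcategory generated by the $R(-i)$ with $a\le i\le b$. In case (2) take $[a,b]=[0,w]$. This subcategory is $\Perf(\AAA)$ for the connective associative ring $\AAA$ of endomorphisms of $\bigoplus_iR(-i)$. The functor $M\mapsto\bar M$ is base change along $\AAA\to\prod_i\gr^0R$. This map is surjective on $\pi_0$, and its kernel lies in the Jacobson radical, since that can be tested on the diagonal corners of the matrix ring $\pi_0\AAA$. So Nakayama's lemma applies to perfect modules.

In case (2) it shows that $M$ and its dual are connective, so $M$ is projective. In case (1) let $e$ be the idempotent for the indices in $[0,w]$. The Verdier quotient of $\Perf(\AAA)$ by $\PPP_w(R)$ embeds into the perfect modules over the connective ring $\BBB=\cofib(\AAA e\otimes_{e\AAA e}e\AAA\to\AAA)$, for which $\pi_0\BBB=\pi_0\AAA/(e)$. The image of $M$ becomes zero after base change along $\BBB\to\prod_{i\notin[0,w]}\gr^0R$. So it is zero, which means that $M\in\PPP_w(R)$.
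\end{proof}

\section{Frames and windows}
\label{Se:frames}

The following is a variant of the notions in \cite{Lau:Higher, GM}.

\begin{Defn}
A frame $\ul R=(R,L,\sigma)$ consists of a filtered ring $R$, a graded $R_0$-algebra $L$ with $L_0=R_0$ for which all multiplications $L_i\otimes_{R_0}L_k\to L_{i+k}$ are isomorphisms, and a homomorphism of graded rings $\sigma:R\to L$.

For $M\in\PPP_w(R)$ put $\sigma^*M=(M\otimes_{R,\sigma}L)_0\in\Perf(R_0)$. A window with weights in $[0,w]$ is an object $M\in\PPP_w(R)$ with an isomorphism $\sigma^*M\cong M_0$. We write $\Win_w(\ul R)$ for the stable $\infty$-category of these windows.
\end{Defn}

In the examples $L_i$ is the $i$-th power of the ideal of a prism, and $\sigma$ is the collection of the divided Frobenius maps. A homomorphism of frames induces a base change functor on windows. Notation such as $\PPP_w(\ul R)$ or $\ul R/\Fil^j$ refers to the underlying filtered ring.

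\begin{Lemma}
\label{Le:step}
Let $\ul R\to\ul R'$ be a homomorphism of frames which is an isomorphism on $\gr^i$ for $i<w$. Assume that the commutative square
\[
\xymatrix@M+0.2em{
R \ar[r] \ar[d]_\sigma & R' \ar[d]^\sigma \ar@{-->}[dl]_{\tilde\sigma}\\
L \ar[r] & L'
}
\]
of graded rings has a diagonal $\tilde\sigma$. Then $\Win_w(\ul R)\to\Win_w(\ul R')$ is an equivalence.
\end{Lemma}

\begin{proof}
By Lemma \ref{Le:glue}, a window over $\ul R$ consists of $M'\in\PPP_w(R')$ and $N\in\Perf(R_0)$ together with isomorphisms $N\otimes_{R_0}R'_0\cong M'_0$ and $\tilde\sigma^*M'\cong N$. The second isomorphism eliminates $N$. What remains is $M'$ with an isomorphism $\sigma^*M'=\tilde\sigma^*M'\otimes_{R_0}R'_0\cong M'_0$.
\end{proof}

Let $\Lambda$ be the $(p,q-1)$-adic completion of $\ZZ_p[q^{1/p^\infty}]$, with the Frobenius $\varphi(q)=q^p$. Put
\[
\mu=q-1,\qquad d_n=(q^{p^n}-1)/(q-1),\qquad d=d_1 .
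\]
Then $d_0=1$, $d_{n+1}=d\,\varphi(d_n)=d_n\,\varphi^n(d)$, and $\varphi(\mu)=d\mu$. We have a frame $(\Lambda[t],\Lambda[u^{\pm1}],\sigma)$, where $u$ has degree $1$, $\sigma=\varphi$ on $\Lambda$, and $\sigma(t)=du^{-1}$.

\begin{Defn}
A complete frame is a frame $\ul R$ with a homomorphism from the frame just described, such that $R_0$ is connective and $(p,d)$-complete. Note that then $L=R_0[u^{\pm1}]$.
\end{Defn}

\begin{Lemma}
\label{Le:limit}
For a connective $(p,d)$-complete $\Lambda$-algebra $A$ we have
\[
\Perf(A)=\varprojlim_n\Perf(A/d_n).
\]
\end{Lemma}

\begin{proof}
If a connective ring is complete with respect to finitely many elements, its perfect modules are the compatible systems of perfect modules over the quotients by powers of these elements \cite[\S 8.3]{SAG}. Applied to $p\in A/d_n$, this identifies the right hand side with the limit of $\Perf(A/(p^k,d_n))$ over $k$ and $n$. We have $d_n\equiv\mu^{p^n-1}$ modulo $p$ and $d_n\in(p,\mu)^n$. So the $(p^k,d_n)$ are regular sequences in $\Lambda$, and the ideals they generate are cofinal with the ideals $(p^k,d^k)$. Now apply the same fact to $p,d\in A$.
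\end{proof}

\begin{Thm}
\label{Th:invariance}
Let $\ul R\to\ul R'$ be a homomorphism of complete frames which is an isomorphism on $\gr^i$ for $i\le w$. Then $\Win_w(\ul R)\to\Win_w(\ul R')$ is an equivalence.
\end{Thm}

\begin{proof}
Write $A=R_0$ and $B=R'_0$. With $R/td_n=R\otimes_{\Lambda[t]}\Lambda[t]/(td_n)$, we define for $n\ge 0$
\[
R^{(n)}=R/td_n\times_{R'/td_n}R',
\qquad
A_n=A/d_n\times_{B/d_n}B .
\]
This gives a tower of graded rings $R\to\ldots\to R^{(1)}\to R^{(0)}\to R'$.

{\it Step 1: The filtered modules.}
Let $K$ be the fibre of $R\to R'$, so that $\gr^iK=0$ for $i\le w$. The fibre of $R^{(n)}\to R'$ is $K/td_n$, and $\gr^i(K/td_n)$ is the cofibre of a map $\gr^{i+1}K\to\gr^iK$. It vanishes for $i<w$. Hence $R^{(n)}$ is a filtered ring, and all maps in the tower are isomorphisms on $\gr^i$ for $i<w$. By inverting $t$ we see that $R^{(n)}_0=A_n$. Lemma \ref{Le:glue} gives
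\begin{equation}
\label{Eq:Pn}
\PPP_w(R^{(n)})=\PPP_w(R')\times_{\Perf(B)}\Perf(A_n),
\end{equation}
and the same formula with $R$ and $A$ in place of $R^{(n)}$ and $A_n$.

{\it Step 2: The Frobenius.}
We have $\sigma(td_n)=d_{n+1}u^{-1}$. So $\sigma$ induces homomorphisms of discrete graded rings $\Lambda[t]/(td_n)\to(\Lambda/d_{n+1})[u^{\pm1}]$, compatible in $n$. By base change to $\ul R$ and $\ul R'$ and passage to the fibre product we obtain compatible homomorphisms
\[
\tilde\sigma_n:R^{(n)}\to A_{n+1}[u^{\pm1}].
\]
The composition of $\tilde\sigma_n$ with $A_{n+1}\to A_n$ makes $R^{(n)}$ a frame, and the tower becomes a tower of frames. For the homomorphism $\ul R^{(n+1)}\to\ul R^{(n)}$, the map $\tilde\sigma_n$ is a diagonal as in Lemma \ref{Le:step}. Hence this homomorphism induces an equivalence on windows. So does $\ul R^{(0)}\to\ul R'$, by \eqref{Eq:Pn} and because $A_0=B$.

{\it Step 3: The limit.}
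The map $B\to B/d_n$ is surjective on $\pi_0$. Milnor patching \cite[Theorem 16.2.0.2 and \S 16.2.3]{SAG} therefore gives
\[
\Perf(A_n)=\Perf(A/d_n)\times_{\Perf(B/d_n)}\Perf(B).
\]
By Lemma \ref{Le:limit} for $A$ and for $B$, the limit of these categories is $\Perf(A)$. Then \eqref{Eq:Pn} shows that $\varprojlim_n\PPP_w(R^{(n)})=\PPP_w(R)$. The category of windows is an equalizer, and so it commutes with these limits. Using Step 2 we get
\[
\Win_w(\ul R)=\varprojlim_n\Win_w(\ul R^{(n)})=\Win_w(\ul R').
\qedhere
\]
\end{proof}

\section{$F$-gauges over semiperfectoid rings}
\label{Se:gauges}

Let $O$ be the $p$-completion of $\ZZ_p[\mu_{p^\infty}]$. We call a $p$-complete animated ring $S$ semiperfectoid if it admits a homomorphism from $O$ and if the Frobenius of the discrete ring $\pi_0S/p\pi_0S$ is surjective. Such a ring is called quasiregular if it is discrete and quasi-syntomic. Every $p$-complete animated ring has a quasi-syntomic cover whose \v Cech nerve consists of semiperfectoid rings.

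We write $\Delta_S$ for absolute prismatic cohomology and $N^i\Delta_S$ for its Nygaard filtration. The following known facts will be used.

\begin{enumerate}
\item[(P1)]
For semiperfectoid $S$, the ring $\Delta_S$ with its ideal $I$ is the initial animated prism over $S$, and its formation commutes with completed pushouts. The $N^i\Delta_S$ are connective and complete, and $\gr^0=S$. The Frobenius $N^i\Delta_S\to I^i$ defines a functorial frame
\[
\ul\Delta(S)=\Big(\bigoplus_{i\in\ZZ}N^i\Delta_S,\ \bigoplus_{i\in\ZZ}I^i,\ \sigma\Big).
\]
The prism of $O$ is $(\Lambda,(d))$, and $\mu\in N^1\Lambda$. So a choice of $O\to S$ makes $\ul\Delta(S)$ a complete frame. See \cite[\S 5]{BL1}, \cite[Corollary 7.18]{BL2}, and \cite[\S 6]{GM}.

\item[(P2)]
Perfect $F$-gauges satisfy quasi-syntomic descent. Over a semiperfectoid ring $S$ they are the perfect graded modules $M$ over $\ul\Delta(S)$ with an isomorphism $\sigma^*M\cong M[1/t]_0$. The Hodge--Tate weights are the degrees in which $\bar M$ is non-zero, so that $\OOO\{-1\}$ has weight $1$. See \cite[\S\S 5.5, 6.1]{Bhatt:Gauges} and \cite[\S 6]{GM}.

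\item[(P3)]
There is a natural homomorphism of filtered rings $N^\bullet\Delta_S\to\Fil^\bullet\dR_S$. It is an isomorphism on $\gr^i$ for $i\le p-1$. See \cite[Construction 5.5.3 and Proposition 5.5.12]{BL1}.

\item[(P4)]
If $S$ is quasiregular, then $\Delta_S$ is discrete and $d$-torsion free, and $N^i\Delta_S$ is the ideal $\varphi^{-1}(I^i)$. Assume that $S$ is also $p$-torsion free. Then the graded pieces of $N^\bullet\Delta_S$ are $p$-torsion free. Moreover both $\Delta_{S/p}$ and $\dR_S$ are identified with the torsion free ring $A_{\cris}(S/p)$, compatibly with the projections to $S/p$. The Hodge filtration becomes the filtration by the divided powers $\III^{[i]}$ of the kernel of $A_{\cris}(S/p)\to S$, and its graded pieces are torsion free. See \cite[\S\S 7, 12, 15]{BS} and \cite[\S\S 5, 8]{BMS}.
\end{enumerate}

An element $x$ in the kernel of $\pi_0\Delta_S\to\pi_0S$ satisfies $x^p\equiv\varphi(x)\equiv 0$ modulo $(p,d)$. So this kernel lies in the Jacobson radical, and Lemma \ref{Le:Nakayama} gives $\FG_w(\Spf S)=\Win_w(\ul\Delta(S))$.

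Let $P'\to P$ be a homomorphism of $p$-complete animated rings which is surjective on $\pi_0$. Let $X'$ be a formal scheme over $P'$, and let $X=X'\otimes_{P'}P$. If a $P'$-algebra $S'$ is semiperfectoid, so is $S'\hatotimes_{P'}P$. Descent therefore gives
\begin{equation}
\label{Eq:descent}
\FG_w(X)=\varprojlim_{\Spf S'\to X'}\Win_w\big(\ul\Delta(S'\hatotimes_{P'}P)\big),
\end{equation}
where $S'$ runs through the semiperfectoid rings over $X'$ of suitably bounded cardinality. The case $P=P'$ is included.

\section{Divided powers of higher order}
\label{Se:GM}

Let $P'\to P$ and $X\subseteq X'$ be as above, and let $1\le j\le p$. For a $p$-complete animated ring $S$ we denote by $D(S)$ the filtered ring $\Fil^\bullet\dR_S/\Fil^j$. For semiperfectoid $S$ it is equal to $\ul\Delta(S)/\Fil^j$ by (P3).

\begin{Defn}
Divided powers of order $j$ on $P'\to P$ consist of a homomorphism of $\dR_{P'}$-algebras $\rho:\dR_P\to D(P')_0$, together with a homotopy of $\dR_{P'}$-algebra homomorphisms from the composition $\dR_P\to D(P')_0\to D(P)_0$ to the projection. In other words, they are a diagonal in \eqref{Eq:square}.
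\end{Defn}

\begin{Lemma}
\label{Le:examples}
The following surjections carry divided powers of order $j$.
\begin{enumerate}
\item $\ZZ_p\to\ZZ/p^m$, and $\ZZ/p^n\to\ZZ/p^m$ for $n\ge m$, if $m\ge 1$ and $j\le p-1$.
\item $\ZZ_p[x]/x^a\to\ZZ_p[x]/x^b$ for $a\ge b\ge 1$, if $ja\le pb$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use the description of derived de Rham cohomology by PD envelopes \cite[\S 3]{Bhatt:dR}.

(1) Base change from $\ZZ_p[y]\to\ZZ_p$ shows that $\dR_{\ZZ/p^m}$ is the discrete ring $\ZZ_p\langle y\rangle^\wedge/(y-p^m)$. Its quotient by $\Fil^j$ is $\ZZ/p^{mj}$, and the projection kills $y^{[k]}$ for $k\ge j$. Let $\rho$ be induced by the homomorphism
\[
\dR_{\ZZ/p^m}\to\ZZ_p,\qquad y^{[k]}\mapsto p^{mk}/k! .
\]
All rings involved are discrete, so it suffices that the two triangles commute. They do if $p^{mk}/k!$ is divisible by $p^{mj}$ for all $k\ge j$, and likewise with $n$ in place of $m$. This is clear for $k<p$. For $k\ge p$ we have $k-v_p(k!)\ge k-(k-1)/(p-1)\ge p-1$, and hence $mk-v_p(k!)\ge m(p-1)\ge mj$.

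(2) The ring $\dR_{\ZZ_p[x]/x^b}$ is represented by the differential graded algebra $C_b\to C_b\,dx$, where $C_b$ has the topological basis $x^i/\lfloor i/b\rfloor!$ for $i\ge 0$. The ring $D(\ZZ_p[x]/x^a)_0$ is represented by
\[
\ZZ_p[x]/x^{aj}\to(\ZZ_p[x]/x^{a(j-1)})\,dx .
\]
For $i<aj\le pb$ the integer $\lfloor i/b\rfloor!$ is prime to $p$. So truncation of power series defines a homomorphism $\rho$ of differential graded algebras, and both triangles commute strictly.
\end{proof}

Fix divided powers of order $j$ on $P'\to P$. Let $S'$ be a semiperfectoid $P'$-algebra and $S=S'\hatotimes_{P'}P$. Since $\dR_S=\dR_{S'}\hatotimes_{\dR_{P'}}\dR_P$, the surjection $S'\to S$ inherits divided powers of order $j$. Composing with $\Delta_S\to\dR_S$, we obtain a homomorphism of $\Delta_{S'}$-algebras
\begin{equation}
\label{Eq:r}
r:\Delta_S\to D(S')_0
\end{equation}
which lifts the projection $\Delta_S\to D(S)_0$ and is functorial in $S'$.

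\subsection*{The relative frame}

\begin{Lemma}
\label{Le:relative}
There is a factorization
\[
\ul\Delta(S')\to\ul\Delta(S'/S)\to\ul\Delta(S)
\]
in the category of frames, functorial in $S'$, with the following properties. The second arrow is an isomorphism in degree zero. The projection $\ul\Delta(S')\to D(S')$ extends to a homomorphism of filtered rings $\ul\Delta(S'/S)\to D(S')$ over $D(S)$, which is $r$ in degree zero and is an isomorphism on $\gr^i$ for $i<j$.
\end{Lemma}

\begin{proof}
Consider the filtered ring $C=\ul\Delta(S)\times_{D(S)}D(S')$. The projection $C\to D(S')$ is an isomorphism on $\gr^i$ for $i<j$. The map $r$ defines a section $\Delta_S\to C_0$ of the projection $C_0\to\Delta_S$ in the category of $\Delta_{S'}$-algebras. Put
\[
R=C\times_{C_0[t^{\pm1}]}\Delta_S[t^{\pm1}].
\]
Since $t$ is invertible on the last two terms, $R\to C$ is an isomorphism on all graded pieces. So $R$ is a filtered ring, and $R_0=\Delta_S$. Because the section is $\Delta_{S'}$-linear, the homomorphism $\ul\Delta(S')\to C$ lifts to $R$. The homomorphism $R\to C\to\ul\Delta(S)$ is the identity in degree zero. Its composition with the map $\sigma$ of $\ul\Delta(S)$ makes $R$ a frame, which we call $\ul\Delta(S'/S)$. It has all the required properties.
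\end{proof}

\begin{Prop}
\label{Pr:relative}
For $w<j$ the functor
\[
\Win_w(\ul\Delta(S'))\to\Win_w(\ul\Delta(S'/S))
\]
is an equivalence. A window is projective iff its image is projective.
\end{Prop}

\begin{proof}
After a choice of $O\to S'$ both frames are complete. By Lemma \ref{Le:relative} the homomorphism between them is an isomorphism on $\gr^i$ for $i<j$. Apply Theorem \ref{Th:invariance} and Lemma \ref{Le:Nakayama}(2). The latter applies to the relative frame because the kernel of $\pi_0\Delta_S\to\pi_0S'$ is contained in the kernel of $\pi_0\Delta_S\to\pi_0S$.
\end{proof}

\subsection*{Lifts of the Hodge filtration}

A window $M$ over $\ul\Delta(S)$ has a Hodge filtration, which is its image in $\PPP_w(D(S))$. It also has a value on the thickening, which is $r^*M_0\in\Perf(D(S')_0)$. Together they define an object $h(M)$ of the category
\[
H(S'/S)=\PPP_w(D(S))\times_{\Perf(D(S)_0)}\Perf(D(S')_0).
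\]

\begin{Defn}
\label{De:lift}
A lift of the Hodge filtration of $M$ is an object of $\PPP_w(D(S'))$ together with an isomorphism between its image in $H(S'/S)$ and $h(M)$. For $E\in\FG_w(X)$, a lift of the Hodge filtration to $X'$ is a compatible system of such lifts for all semiperfectoid $S'$ over $X'$.
\end{Defn}

\begin{Remark}
By Lemma \ref{Le:glue}, the notion of lift does not change if $D$ is replaced by $\dR/\Fil^{\max(w,1)}$. For $w=1$ it is therefore the classical notion, a lift of the filtration from $S$ to $S'$. For larger $w$, filtered modules over the Hodge filtered de Rham complex take the place of filtrations satisfying Griffiths transversality; compare \cite{Ogus} and \cite[\S 2.5]{Bhatt:Gauges}.
\end{Remark}

\begin{Thm}
\label{Th:GM}
Let $P'\to P$ carry divided powers of order $j$, and let $w<j\le p$. Then $\FG_w(X')$ is equivalent to the category of objects $E\in\FG_w(X)$ equipped with a lift of the Hodge filtration to $X'$.
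\end{Thm}

\begin{proof}
Let $S'$ be semiperfectoid over $X'$. The frames $\ul\Delta(S'/S)$ and $\ul\Delta(S)$ agree in degree zero, and $\sigma$ of the first factors through the second. Hence
\[
\Win_w(\ul\Delta(S'/S))=\Win_w(\ul\Delta(S))\times_{\PPP_w(\ul\Delta(S))}\PPP_w(\ul\Delta(S'/S)).
\]
Lemma \ref{Le:glue} gives
\begin{align*}
\PPP_w(\ul\Delta(S'/S))&=\PPP_w(D(S'))\times_{\Perf(D(S')_0)}\Perf(\Delta_S),\\
\PPP_w(\ul\Delta(S))&=\PPP_w(D(S))\times_{\Perf(D(S)_0)}\Perf(\Delta_S)\\
&=H(S'/S)\times_{\Perf(D(S')_0)}\Perf(\Delta_S).
\end{align*}
Together with Proposition \ref{Pr:relative}, this shows that the square
\[
\xymatrix@M+0.2em{
\Win_w(\ul\Delta(S')) \ar[r] \ar[d] & \PPP_w(D(S')) \ar[d] \\
\Win_w(\ul\Delta(S)) \ar[r]^-h & H(S'/S)
}
\]
is cartesian. The square is functorial in $S'$; a map $O\to S'$ was chosen only to prove that it is cartesian. The theorem follows by taking the limit \eqref{Eq:descent}.
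\end{proof}

\begin{Remark}
\label{Rk:mod-pn}
The hypotheses of Theorem \ref{Th:invariance} and of Lemmas \ref{Le:glue} and \ref{Le:Nakayama} are stable under reduction of all frames modulo $p^n$. So Proposition \ref{Pr:relative} and Theorem \ref{Th:GM} also hold for $F$-gauges with coefficients in $\ZZ/p^n$.
\end{Remark}

\begin{Remark}
For an example in characteristic $p$, let $x$ be a non-zero divisor in an $\FF_p$-algebra $T$, and let $w\le p-2$. By Lemma \ref{Le:examples}(2) with $j=w+1$, the theorem applies to $T/x^{b+1}\to T/x^b$ for every $b\ge w+1$.
\end{Remark}

\section{Divided crystals}
\label{Se:divided}

We now take $\ZZ_p\to\FF_p$ with the divided powers of order $j=p-1$ from Lemma \ref{Le:examples}. For semiperfectoid $S$ we write
\[
\ul A_{\cris}(S)=\ul\Delta(S/S_0),\qquad S_0=S/p .
\]
This frame is built from the derived crystalline cohomology $\Delta_{S_0}$ and the derived de Rham cohomology of $S$ and $S_0$. Prisms of mixed characteristic do not enter its definition. The next lemma shows that it encodes the divided Frobenius maps of \cite{FM}, which are constructed on derived de Rham cohomology in \cite{AMMN}.

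\begin{Lemma}
\label{Le:Acris}
For $i\le p-1$, the component of degree $i$ of $\ul A_{\cris}(S)$ is naturally isomorphic to $\Fil^i\dR_S$. If $S$ is quasiregular and $p$-torsion free, this component is $\III^{[i]}\subseteq A_{\cris}(S_0)$, and $\sigma$ is given on it by $p^{-i}\varphi$, where $I$ is trivialized by $p$.
\end{Lemma}

\begin{proof}
The map $\rho$ comes from a homomorphism $\dR_{\FF_p}\to\ZZ_p$. So the map $r$ of \eqref{Eq:r} lifts to
\[
\tilde r:\Delta_{S_0}\to\dR_{S_0}\to\dR_S ,
\]
and $\tilde r$ is defined for all $p$-complete animated rings $S$. We claim that it is an isomorphism.

For $S$ quasiregular and $p$-torsion free, (P4) identifies $\tilde r$ with a ring endomorphism of $A_{\cris}(S_0)$ over $S_0$. The kernel of $A_{\cris}(S_0)/p\to S_0$ is killed by the Frobenius, so $W(S_0^\flat)\to S_0$ has only one lift to $A_{\cris}(S_0)$. Thus $\tilde r$ fixes the image of $W(S_0^\flat)$. As $A_{\cris}(S_0)$ is torsion free, $\tilde r$ fixes the divided powers too, and it is the identity. The claim for completed polynomial rings follows by quasi-syntomic descent. The general case follows since both sides commute with $p$-completed sifted colimits.

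By Lemma \ref{Le:relative}, the component of degree $i\le p-1$ is the fibre of $\Delta_{S_0}\to\dR_S/\Fil^i$, which is $\Fil^i\dR_S$ by the claim. The last assertion holds because $p^i\sigma=\varphi$ in degree $i$.
\end{proof}

\begin{Defn}
\label{De:DC}
For $0\le w\le p-1$, the category of divided crystals over $X$ with weights in $[0,w]$ is
\[
\DC_w(X)=\varprojlim_{\Spf S\to X}\Win_w(\ul A_{\cris}(S)),
\]
where $S$ is semiperfectoid. A divided crystal is locally free if all its values are projective.
\end{Defn}

Base change along $\ul\Delta(S)\to\ul A_{\cris}(S)$ defines a functor $\FG_w(X)\to\DC_w(X)$.

\begin{Thm}
\label{Th:DC}
For $0\le w\le p-2$ and every $p$-adic formal scheme $X$, the functor $\FG_w(X)\to\DC_w(X)$ is an equivalence, and vector bundles correspond to locally free divided crystals. The same holds with coefficients in $\ZZ/p^n$.
\end{Thm}

\begin{proof}
Apply Proposition \ref{Pr:relative} and Remark \ref{Rk:mod-pn} with $j=p-1$, and pass to the limit \eqref{Eq:descent}.
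\end{proof}

In particular, divided crystals of these weights satisfy quasi-syntomic descent. For a divided crystal $\MMM$ with values $M(S)$, let $R\Gamma(X,\MMM_i)$ be the limit of the $M(S)_i$, and let $\Phi_i$ be the composition $M(S)_i\to\sigma^*M(S)\cong M(S)_0$, where again $I$ is trivialized by $p$.

\begin{Cor}
\label{Co:cohomology}
Let $E\in\FG_{p-2}(X)$ have the divided crystal $\MMM$. For $0\le i\le p-2$ the complex $R\Gamma(X^{\syn},E\{i\})$ is the fibre of
\[
t^i-\Phi_i:R\Gamma(X,\MMM_i)\to R\Gamma(X,\MMM_0).
\]
\end{Cor}

\begin{proof}
We have to compute the complex of maps $\OOO\{-i\}\to E$ in $\FG_{p-2}(X)$. Over crystalline prisms the Breuil--Kisin twist is canonically trivial \cite[\S 2.6]{BL1}. Hence the divided crystal of $\OOO\{-i\}$ is free on one generator $e$ of degree $i$ with $\Phi_i(e)=t^ie$. The complex of maps from this window to $M(S)$ is the fibre of $t^i-\Phi_i:M(S)_i\to M(S)_0$. Now use Theorem \ref{Th:DC}.
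\end{proof}

\begin{Remark}
\label{Rk:sharp}
A classical example shows that Theorem \ref{Th:DC} fails for $w=p-1$ and $X=\Spf O$. Consider the window over $\ul\Delta(O)$ which is free on a generator of degree $p-1$, with the Frobenius structure given by the trivialization $d$ of $I$. Its maps to the unit window are the solutions $x\in N^{p-1}\Lambda$ of $\varphi(x)=d^{p-1}x$. Over $\ul A_{\cris}(O)$ they are the solutions in $\III^{[p-1]}$. Since $\mu^{p-1}\equiv d$ modulo $p$, the element $\mu^{p-1}/p$ lies in $\III^{[p-1]}$. It is a solution, and it does not lie in $\Lambda$.
\end{Remark}

\section{Explicit divided crystals}
\label{Se:explicit}

In this section $X$ is quasi-syntomic and flat over $\ZZ_p$, and $w\le p-2$. By descent it suffices to evaluate divided crystals on the semiperfectoid objects $S$ of the quasi-syntomic site of $X$. These are quasiregular and $p$-torsion free. We write $A=A_{\cris}(S_0)$, and $R$ for the filtered ring of $\ul A_{\cris}(S)$.

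Call $M\in\PPP_w(R)$ elementary if it is a finite direct sum of modules $V\otimes_AR(-k)$ with $0\le k\le w$, where $V$ is a finite projective $A$-module or the reduction of one modulo a power of $p$.

\begin{Lemma}
\label{Le:elementary}
Let $M$ be elementary. For $0\le i\le w$ the component $M_i$ is a submodule of the discrete module $M_0$. Mapping spaces between elementary windows are discrete. They consist of the $A$-linear maps in degree zero which preserve these submodules and commute with all $\Phi_i$.
\end{Lemma}

\begin{proof}
The first assertion follows from Lemma \ref{Le:Acris}, because $A$ and $A/\III^{[i]}$ are torsion free. The space of maps from $V\otimes_AR(-k)$ to $M'$ is the space of $A$-linear maps $V\to M'_k$, which is discrete. Moreover $\sigma^*(V\otimes_AR(-k))=V\otimes_{A,\varphi}A$ is discrete, and a window structure is given on this summand by the linearization of $\Phi_k|_V$. The lemma follows.
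\end{proof}

\begin{Prop}
The locally free objects of $\DC_w(X)$ are the objects of Definition \ref{De:Int-DC}.
\end{Prop}

\begin{proof}
Let $M\in\PPP_w(R)$ be projective. The kernel of $A/p\to S_0$ is a nil-ideal, so each $\bar M_k$ lifts to a finite projective $A$-module $V_k$. Choose lifts $V_k\to M_k$. The resulting map $\bigoplus_kV_k\otimes_AR(-k)\to M$ is an isomorphism by Nakayama's lemma, as in Lemma \ref{Le:Nakayama}. Thus $M$ is elementary, and $M_i=\bigoplus_k\III^{[i-k]}V_k$ for $i\le w$.

A window structure on $M$ is a $\varphi$-linear map $\Psi:\bigoplus_kV_k\to M_0$ with bijective linearization. It gives $\Phi_0=p^k\Psi$ on $V_k$ and $\Phi_i=p^{-i}\Phi_0$ on $M_i$. Conversely, given maps $\Phi_i$ with $p^i\Phi_i=\Phi_0$, put $\Psi=\Phi_k$ on $V_k$. Since $\varphi(\III^{[i]})\subseteq p^iA$ for $i\le w$, the images of the $\Phi_i$ generate the same submodule as the image of $\Psi$. A surjection between projective modules of the same rank is bijective. So the two kinds of structure correspond, and the morphisms agree by Lemma \ref{Le:elementary}.
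\end{proof}

\subsection*{Torsion Fontaine--Laffaille modules}

Let $p\ge 3$, and let $X$ be smooth over $W(k)$ for a perfect field $k$. Let $\MF(X)$ be Faltings' category of $p$-power torsion Fontaine--Laffaille modules with weights in $[0,p-2]$. We recall three facts from \cite[\S II]{Faltings:Crystalline}, in particular from Theorems 2.1 and 2.3 there.
\begin{enumerate}
\item The category is abelian, and its morphisms are strict for the filtrations.
\item On small affine open subsets $\Spf T$, each object $U$ is a direct sum of filtered modules $T/p^e$ with a single jump.
\item For a lift $T\to A$ of $T\to S$, the module $U\otimes_TA$ carries the product filtration and divided Frobenius maps $\Phi_i$ for $i\le p-2$. The Taylor series of the connection makes these data independent of the lift.
\end{enumerate}

\begin{Thm}
\label{Th:Faltings}
There is an exact fully faithful functor $\MF(X)\to\FG_{p-2}(X)$, and its values are coherent sheaves on $X^{\syn}$.
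\end{Thm}

\begin{proof}
For $U\in\MF(X)$ put $M(S)=(\bigoplus_i\Fil^iU)\otimes_{T[t]}R$. By (2) this is elementary, and its components are the steps of the product filtration of $U\otimes_TA$. By (3) and Lemma \ref{Le:elementary} it is a window which is independent of choices and functorial in $S$. We obtain a functor $\MF(X)\to\DC_{p-2}(X)$. By (1) it sends short exact sequences to cofibre sequences.

By Lemma \ref{Le:elementary}, a map between the images of $U$ and $U'$ is a compatible system of maps $U\otimes_TA\to U'\otimes_TA$ which preserve the filtrations and the $\Phi_i$. A compatible system of linear maps is a map of crystals, because crystals satisfy quasi-syntomic descent \cite[\S 2.5]{Bhatt:Gauges}. Thus it is a horizontal map $f:U\to U'$. Now let $S$ be obtained from $T\hatotimes O$ by adjoining all $p$-power roots of \'etale coordinates. Their Teichm\"uller lifts define a Frobenius equivariant map $T\to A$. Both $T\to S$ and $T\to A$ are faithfully flat modulo every power of $p$. Reducing to $S$, we see that $f$ preserves the filtration. Working over $A$, we then see that $f$ commutes with the divided Frobenius maps. So the functor is fully faithful, and we compose it with the inverse of the equivalence in Theorem \ref{Th:DC}.

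If $pU=0$, then $M(S)$ is a projective window over $\ul A_{\cris}(S)/p$. By Theorem \ref{Th:DC} with coefficients in $\FF_p$, the associated $F$-gauge is a vector bundle on $X^{\syn}\otimes\FF_p$, and hence a coherent sheaf on $X^{\syn}$. Every object of $\MF(X)$ is a successive extension of objects killed by $p$, so the last assertion follows.
\end{proof}

\section{Lifting in arbitrary weight}
\label{Se:all}

Let $w\ge 0$ be arbitrary, and put $j=w+1$ and $c=\lceil j/(p-1)\rceil$. In this section `complete' means $(p,I)$-complete.

Let $T$ be a term of the \v Cech nerve of $\ZZ_p\to O$, that is, a completed tensor power of $O$. It is quasiregular and $p$-torsion free. We use one of the factors to view $\Delta_T$ as a $\Lambda$-algebra. The objects constructed below do not depend on this choice and are functorial in $T$. Put
\[
J=\{x\in\Delta_T\mid\varphi^k(x)\in N^j\Delta_T\text{ for all }k\ge 0\},
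\qquad Q=\Delta_T/J .
\]

\begin{Lemma}
\label{Le:Q}
The discrete ring $Q$ is a complete $\delta$-ring without $p$-torsion and without $d$-torsion. We have $\varphi(J)\subseteq d^jJ$ and $p^c\in dQ$.
\end{Lemma}

\begin{proof}
We have $\varphi^k(d)\equiv p$ modulo $\mu$, and $\mu\in N^1$. So $\varphi^k(d)$ acts as $p$ on the Nygaard graded pieces, which are torsion free by (P4). Hence $p$ and all $\varphi^k(d)$ are non-zero divisors in $\Delta_T/N^j$. The ring $Q$ is the image of
\[
(\varphi^k)_k:\Delta_T\to\prod_{k\ge 0}\Delta_T/N^j ,
\]
which is a map of complete modules. So $Q$ is complete and has no $p$-torsion and no $d$-torsion. Since $\varphi$ preserves $J$, it is a $\delta$-ring.

For $x\in J$ we can write $\varphi(x)=d^jy$. As $\varphi(x)\in J$ and $Q$ has no $d$-torsion, we get $y\in J$. Finally $\mu^j\in J$, because $\mu$ divides $\varphi^k(\mu)$. The image of $\mu$ in $\Lambda/d\cong O$ is $\zeta_p-1$, whose $(p-1)$-st power divides $p$. Hence $p^c\in(d,\mu^j)$.
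\end{proof}

For $m\ge 1$ let $Q_m$ be $\pi_0$ of the completion of $\Delta_{T/p^m}\otimes_{\Delta_T}Q$. It is a complete discrete $\delta$-ring by \cite[Lemma 2.18]{BS}. It is the quotient of $\Delta_{T/p^m}$ by the smallest complete ideal $J_m$ which contains the image of $J$. We also allow $m=\infty$, with $T/p^\infty=T$ and $Q_\infty=Q$.

\begin{Lemma}
\label{Le:Qm}
\begin{enumerate}
\item We have $J_m\subseteq N^j\Delta_{T/p^m}$ and $\varphi(J_m)\subseteq d^jJ_m$.
\item For $m\ge c$ there is a unique homomorphism of $\delta$-algebras $r:Q_m\to Q$ over $Q$.
\item For $m\ge 1$ the natural map $Q_{m+c}\to Q_m$ is the composition of $r:Q_{m+c}\to Q$ and $Q\to Q_m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The kernel of the semilinear map $d^{-j}\varphi:N^j\Delta_{T/p^m}\to Q_m$ is a complete ideal, and it contains the image of $J$. This proves (1).

Let $C$ be a complete discrete $\delta$-algebra over $Q$. By the universal property in (P1), homomorphisms $Q_m\to C$ of $\delta$-algebras over $Q$ correspond to homomorphisms of animated $T$-algebras from $T/p^m$ to the derived quotient $C/d$. These in turn correspond to elements $x\in C$ with $dx=p^m$.

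By Lemma \ref{Le:Q} there is a unique $y\in Q$ with $dy=p^c$. For $m\ge c$ the element $p^{m-c}y$ is the only solution of $dx=p^m$ in $Q$, which proves (2). Let $x_m\in Q_m$ be the universal solution. The two maps in (3) correspond to $p^cx_m$ and $p^my$, and both elements are equal to $dx_my$.
\end{proof}

We turn these rings into frames. Let $\JJJ_m$ be the graded ideal of $\ul\Delta(T/p^m)$ whose component of degree $i$ is
\[
\{x\in J_m\cap N^i\Delta_{T/p^m}\mid d^{-i}\varphi(x)\in J_m\}.
\]
By Lemma \ref{Le:Qm}(1), this component is $J_m$ for $i\le j$. Thus $\gr^i\JJJ_m=0$ for $i\le w$, and the quotient by $\JJJ_m$ is a frame $\ul Q_m$ with $Q_m$ in degree zero. For a semiperfectoid $T$-algebra $S$ put
\[
\ul Q_m(S)=\ul\Delta(S/p^m)\hatotimes_{\ul\Delta(T/p^m)}\ul Q_m ,
\]
where the completion is taken in each degree. The fibre of $\ul\Delta(S/p^m)\to\ul Q_m(S)$ is the completed base change of $\JJJ_m$, so its graded pieces vanish in the degrees $i\le w$. It follows that the two frames have the same truncation
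\[
G_m(S):=\ul\Delta(S/p^m)/\Fil^j=\ul Q_m(S)/\Fil^j ,
\]
and Theorem \ref{Th:invariance} gives
\begin{equation}
\label{Eq:WinQ}
\Win_w(\ul\Delta(S/p^m))=\Win_w(\ul Q_m(S)).
\end{equation}

By (P1), the component of degree zero of $\ul Q_m(S)$ is $Q_m(S)=Q_\infty(S)\hatotimes_QQ_m$. So Lemma \ref{Le:Qm} gives homomorphisms of $Q_\infty(S)$-algebras $r:Q_m(S)\to Q_\infty(S)$ for $m\ge c$, together with factorizations of the transition maps as
\begin{equation}
\label{Eq:factor}
Q_{m+c}(S)\xrightarrow{\ r\ }Q_\infty(S)\to Q_m(S).
\end{equation}
They are functorial in $T$ and $S$ with all coherences, since they are obtained by base change from commutative diagrams of discrete rings.

Let $M$ be a window over $\ul\Delta(S/p^{m+2c})$. Using $r$ we can evaluate $M_0$ on $G_\infty(S)_0=\Delta_S/N^j$. By \eqref{Eq:factor}, this value and the image of $M$ in $\PPP_w(G_{m+c}(S))$ define an object of
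\begin{equation}
\label{Eq:HN}
\PPP_w(G_{m+c}(S))\times_{\Perf(G_{m+c}(S)_0)}\Perf(G_\infty(S)_0).
\end{equation}

\begin{Defn}
A lift of the Nygaard filtration of $M$ modulo $p^{m+c}$ is an object $F\in\PPP_w(G_\infty(S))$ with an isomorphism between its image in \eqref{Eq:HN} and the object defined by $M$. For $E\in\FG_w(X_{m+2c})$, a lift to $X$ of the Nygaard filtration of $E|_{X_{m+c}}$ is a compatible system of such lifts for all $T$ and all semiperfectoid $T$-algebras $S$ over $X$.
\end{Defn}

For $E'\in\FG_w(X)$, the images of $E'$ in the categories $\PPP_w(G_\infty(S))$ form a lift of this kind for the restriction of $E'$ to $X_{m+2c}$. We denote it by $N(E')$.

\begin{Thm}
\label{Th:all}
Let $X$ be a $p$-adic formal scheme, and let $w\ge 0$ and $m\ge 1$. Consider the category of pairs $(E,F)$, where $E\in\FG_w(X_{m+2c})$ and $F$ is a lift to $X$ of the Nygaard filtration of $E|_{X_{m+c}}$. There is a functor $\Theta$ from this category to $\FG_w(X)$, with natural isomorphisms
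\[
\Theta(E,F)|_{X_m}\cong E|_{X_m},\qquad N(\Theta(E,F))\cong F,
\]
the second one in the categories $\PPP_w(G_\infty(S))$. Moreover, for $E'\in\FG_w(X)$ there is a natural isomorphism
\[
\Theta(E'|_{X_{m+2c}},N(E'))\cong E' .
\]
\end{Thm}

\begin{proof}
By descent along $\ZZ_p\to O$ and by \eqref{Eq:descent}, it suffices to give a construction for each semiperfectoid $T$-algebra $S$ which is functorial in $T$ and $S$. By \eqref{Eq:WinQ} we may work with windows over the frames $\ul Q_k(S)$. We omit $S$ from the notation. Let $M$ be the window over $\ul Q_{m+2c}$ defined by $E$.

{\it Step 1: The filtered module.}
The module $r^*M_0\in\Perf(Q_\infty)$ and the lift $F\in\PPP_w(G_\infty)$ are identified over $(G_\infty)_0$. By Lemma \ref{Le:glue} they glue to an object $\tilde M\in\PPP_w(\ul Q_\infty)$.

We compare the base changes of $\tilde M$ and of $M$ to $\ul Q_{m+c}$. Their components of degree zero are identified by \eqref{Eq:factor}, with $m+c$ in place of $m$. Their images over $G_{m+c}$ are identified, compatibly, because $F$ is a lift. By Lemma \ref{Le:glue} again, we get an isomorphism
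\begin{equation}
\label{Eq:iso}
\tilde M\otimes\ul Q_{m+c}\cong M\otimes\ul Q_{m+c}
\end{equation}
in $\PPP_w(\ul Q_{m+c})$.

{\it Step 2: The Frobenius.}
Through \eqref{Eq:iso}, the window structure of $M$ gives an isomorphism
\[
\alpha:\sigma^*\tilde M\otimes_{Q_\infty}Q_{m+c}\cong\tilde M_0\otimes_{Q_\infty}Q_{m+c}.
\]
Since $r:Q_{m+c}\to Q_\infty$ is a retraction, $r^*\alpha$ is an isomorphism $\sigma^*\tilde M\cong\tilde M_0$. We define $\Theta(E,F)$ to be the $F$-gauge which corresponds to the window $(\tilde M,r^*\alpha)$ under \eqref{Eq:WinQ}.

{\it Step 3: The properties.}
The image of $\tilde M$ over $G_\infty$ is $F$ by construction. By \eqref{Eq:factor}, the isomorphisms $\alpha$ and $r^*\alpha$ have the same base change to $Q_m$. So \eqref{Eq:iso} becomes an isomorphism of windows over $\ul Q_m$, and \eqref{Eq:WinQ} gives $\Theta(E,F)|_{X_m}\cong E|_{X_m}$.

Finally, let $(E,F)$ come from a window $M'$ over $\ul Q_\infty$. Because $r$ is a retraction, $r^*M_0=M'_0$, and Step 1 returns $\tilde M=M'$. As \eqref{Eq:factor} is a factorization of $Q_\infty$-algebra homomorphisms, \eqref{Eq:iso} is the tautological isomorphism. Hence $\alpha$ is the base change of the window structure of $M'$, and $r^*\alpha$ is that structure itself.
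\end{proof}

\end{document}
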